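\documentclass{article}
\usepackage{amsmath, amssymb, amsthm, hyperref, enumerate}
\usepackage[margin=1.25in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{rmk}{Remark}[section]
\newtheorem{question}{Question}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\vol}{\operatorname{vol}}

\title{Uniform convergence to Siegel-Veech constants\\ in orbit closures without rel}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $\cM$ be an $SL_2(\R)$-orbit closure of translation surfaces with no rel, for instance any orbit closure in $\cH(2g-2)$. We prove that the number of cylinders of length at most $R$, divided by $R^2$, converges to the Siegel-Veech constant of $\cM$ on every surface with dense orbit. Up to any given error, the convergence is uniform on compact sets that avoid finitely many smaller orbit closures. For these loci, this upgrades Dozier's convergence theorem from invariant measures to individual surfaces, and removes the extra averaging from the counting theorem of Eskin-Mirzakhani-Mohammadi. In particular, every translation surface with a single zero has exact quadratic asymptotics.

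The proof shows that expanding circles equidistribute without averaging in time, by raising the transverse dimension of their limit measures.
\end{abstract}

\section{Introduction}
\subsection{Setting}

\paragraph{Basic definitions.} Let $\cH$ be a stratum of unit-area translation surfaces. Write $N(X,R)$ for the number of cylinders of length at most $R$ on $X$, and $\ell(X)$ for the length of the shortest saddle connection. The group $G=SL_2(\R)$ acts on $\cH$. We use the rotations $r_\theta$ and the elements
\[
a_t=\begin{pmatrix}e^t&0\\0&e^{-t}\end{pmatrix},\qquad
u_s=\begin{pmatrix}1&s\\0&1\end{pmatrix},\qquad
v_s=\begin{pmatrix}1&0\\s&1\end{pmatrix}.
\]

\paragraph{Invariant measures.} We rely on the following results of \cite{EM18,EMM15}. Every $G$-orbit closure $\cM$ is cut out locally by real linear equations in period coordinates, and is the support of an ergodic probability measure $\mu_\cM$ in its Lebesgue class. There are countably many orbit closures, and every closed invariant set is a finite union of them. Every ergodic probability measure for the upper triangular subgroup is some $\mu_\cM$. We call $X\in\cM$ \emph{generic} if its orbit is dense in $\cM$.

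We say that $\cM$ \emph{has no rel} if the map from relative to absolute cohomology is injective on its tangent space. This holds in $\cH(2g-2)$, and it passes to smaller orbit closures.

\paragraph{Siegel-Veech constants.} By \cite{EM01}, there is a constant $c(\cM)$ with $N(X,R)\sim c(\cM)R^2$ for $\mu_\cM$-almost every $X$. Dozier proved that $\mu_{\cM_n}\to\mu_\cM$ implies $c(\cM_n)\to c(\cM)$ \cite[Theorem 1.1]{Doz}. He also proved that $N(X,R)\le c_{\max}R^2$ once $R$ exceeds a function of $\ell(X)$, with $c_{\max}$ depending only on $\cH$ \cite[Theorem 1.2]{Doz}. It is conjectured that $N(X,R)/R^2$ converges for every $X$ \cite[\S2.6]{EMM15}.

\subsection{Uniform convergence of counting functions}

Our first result proves this conjecture in the absence of rel, with a uniformity that contains the convergence of the constants.

\begin{thm}\label{thm:count}
Let $\cM$ be an orbit closure with no rel, and let $\epsilon>0$. There is a finite union $\cN$ of proper orbit closures in $\cM$ with the following property. For every compact $F\subset\cM\setminus\cN$ there is $R_0$ such that
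\[
\left|\frac{N(X,R)}{R^2}-c(\cM)\right|<\epsilon\qquad\text{for all }X\in F,\ R\ge R_0.
\]
In particular, $N(X,R)\sim c(\cM)R^2$ for every generic $X\in\cM$.
\end{thm}

\begin{rmk}
The same proof applies to saddle connections, and to cylinders weighted by area. It does not cover orbit closures with rel, such as $\cH(1,1)$, whereas the theorems of \cite{Doz} do. See Section \ref{sec:open}.
\end{rmk}

\subsection{Equidistribution of expanding arcs}

The second result is the dynamical statement behind the first.

\begin{thm}\label{thm:equi}
Let $\cM$ have no rel. Fix $\varphi\in C_c(\cH)$, a bounded interval $J$ and $\epsilon>0$. There is a finite union $\cN$ of proper orbit closures in $\cM$ such that, for every compact $F\subset\cM\setminus\cN$, all sufficiently large $t$ and all $X\in F$, both
\[
\frac1{|J|}\int_J\varphi(a_tu_sX)\,ds\quad\text{and}\quad\frac1{|J|}\int_J\varphi(a_tr_\theta X)\,d\theta
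\]
are within $\epsilon$ of $\int\varphi\,d\mu_\cM$.
\end{thm}

\subsection{Rigidity result for the proofs}

Let $\cN$ be an orbit closure or the empty set. Proposition 2.13 of \cite{EMM15} provides a function $f_\cN:\cH\to[1,\infty]$ that is infinite exactly on $\cN$. It is bounded on compact subsets of $\cH\setminus\cN$, and its sublevel sets are relatively compact there. A bounded element of $G$ changes it by a bounded factor. Finally, there is $B_\cN$ such that, for each $c>0$ and all large $t$,
\begin{equation}\label{eq:margulis}
\int_0^1f_\cN(a_tu_sX)\,ds\le c f_\cN(X)+B_\cN\qquad\text{for all }X.
\end{equation}
The inequality is stated there for circles. The form above follows from
\begin{equation}\label{eq:circle}
a_tr_{-\theta}=v_{-e^{-2t}\tan\theta}\,a_{\log\cos\theta}\,a_tu_{\tan\theta}.
\end{equation}
Passing to the lower semicontinuous envelope preserves these properties, so we assume that $f_\cN$ is lower semicontinuous.

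Let $\cL$ be the set of $u_s$-invariant probability measures $\nu$ on $\cM$ such that
\[
\int f_\cN\,d(a_t\nu)\le B_\cN\qquad\text{for all }t\in\R\text{ and all }\cN\subsetneq\cM,
\]
including $\cN=\emptyset$. This set is compact, convex and $a_t$-invariant.

\begin{prop}\label{prop:main}
If $\cM$ has no rel, every $\nu\in\cL$ equals $\mu_\cM$.
\end{prop}

We first show that the measures in $\cL$ have uniformly positive dimension transverse to the $G$-orbits. We then show that any lower bound short of full dimension can be improved. Exponential mixing finishes the proof.

\subsection{Previous work}

Exact asymptotics on every surface are known for Veech surfaces \cite{Vee89}, for their branched covers \cite{EMS03,EMWM06}, and for the eigenform loci in genus two and some other rank one loci \cite{BSW22,CWY}. As far as we know, no orbit closure of higher rank had been treated. Beyond Veech surfaces, those proofs classify horocycle-invariant measures. The horocycle flow on strata is wilder than in the homogeneous case \cite{CSW}, and we classify only the measures in $\cL$.

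For arbitrary $\cM$, Theorems \ref{thm:count} and \ref{thm:equi} have analogues with an additional average over $t=\log R$ \cite{EMM15}. Forni replaced this average by the removal of a set of times of density zero, and recorded the conjecture that no removal is needed \cite{For19}. We use his argument in Lemma \ref{lem:L}(b).

The three-step scheme comes from homogeneous dynamics \cite{BFLM11,LMW,BH24}. Its last step was carried out for strata by Sanchez \cite{San}. The slicing of boxes in Section \ref{sec:proj} is the multislicing method of B\'enard-He \cite{BH24}. Lemma \ref{lem:slice} is a subcritical projection estimate of Brascamp-Lieb type, related to \cite{BCCT08,BH25,Lin}. Lemma \ref{lem:fourier} is in the tradition of Kaufman and Bourgain \cite{Kau68,Bou10}. We prove the versions that we need. The covering argument of Section \ref{sec:pos} takes the place of a closing lemma.

\subsection{Outline of the paper}
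\begin{itemize}
\item Section \ref{sec:app} gives applications.
\item Section \ref{sec:deduce} deduces both theorems from Proposition \ref{prop:main}.
\item Section \ref{sec:prelim} sets up coordinates, recurrence and the cocycle.
\item Section \ref{sec:pos} proves that the dimension is positive.
\item Section \ref{sec:proj} proves the projection estimates.
\item Section \ref{sec:main} proves Proposition \ref{prop:main}.
\item Section \ref{sec:open} lists open questions.
\end{itemize}

\section{Applications}\label{sec:app}

\subsection{Exact quadratic asymptotics}

\begin{cor}\label{cor:every}
Suppose that $X=(M,\omega)$ has a single zero, or has an involution that negates $\omega$ and fixes every zero. Then $N(X,R)\sim c(\overline{GX})R^2$.
\end{cor}

\begin{proof}
It suffices to check that $\overline{GX}$ has no rel. This is clear for a single zero. In the second case, every surface in $\overline{GX}$ has such an involution, so the tangent space consists of anti-invariant classes. The involution acts trivially on the kernel of the map to absolute cohomology.
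\end{proof}

The second case includes the unfolding of every polygon with horizontal and vertical sides. It also includes the holonomy double cover of every quadratic differential whose zeros all have odd order.

\subsection{Convergence of Siegel-Veech constants}

Theorem \ref{thm:count} contains \cite[Theorem 1.1]{Doz} whenever the limit $\cM$ has no rel. Indeed, if $\mu_{\cM_n}\to\mu_\cM$, then eventually $\cM_n\subset\cM$ by \cite[Theorem 2.3]{EMM15}, and $\cM_n\not\subset\cN$. A typical point of $\cM_n\setminus\cN$ then gives $|c(\cM_n)-c(\cM)|\le\epsilon$.

The proper orbit closures in $\cH(2)$ are closed orbits \cite{McM07}, and $c(\cH(2))=10/\pi$ \cite{EMZ03,Doz}. We obtain the following strengthening of \cite[Theorem 2.1]{Doz}.

\begin{cor}
Every non-Veech surface in $\cH(2)$ satisfies $N(X,R)\sim\frac{10}\pi R^2$. For each $\epsilon>0$ there are finitely many closed orbits such that, on any compact set avoiding them, $|N(X,R)/R^2-10/\pi|<\epsilon$ for all large $R$.
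\end{cor}

By Corollary \ref{cor:every}, the best asymptotic constant in the quadratic upper bound on $\cH(2g-2)$ is exactly $\sup_\cM c(\cM)$.

\section{Proofs of Theorems \ref{thm:count} and \ref{thm:equi}}\label{sec:deduce}

From now on $\cM$ has no rel and $\mu=\mu_\cM$. List the proper orbit closures in $\cM$, together with $\emptyset$, as $\cN_1,\cN_2,\dots$.

\begin{proof}[Proof of Theorem \ref{thm:equi}]
Suppose that the statement fails for horocycles with $J=[0,1]$. For each $n$ there is then a compact set $F_n$ avoiding $\cN_1,\dots,\cN_n$ on which it fails at arbitrarily large times. By \eqref{eq:margulis}, we may choose a failing pair $(X_n,t_n)$ with $t_n\ge 2n$ and
\[
\int_0^1f_{\cN_i}(a_tu_sX_n)\,ds\le B_{\cN_i}+1/n\qquad(i\le n,\ t\ge t_n-n).
\]
Every limit of the arcs $\{a_{t_n}u_sX_n\}$ lies in $\cL$. By Proposition \ref{prop:main} it equals $\mu$, a contradiction.

Other intervals reduce to $[0,1]$ by translation and conjugation by $a_t$. For circles, cut $J$ into short intervals, rotate the base point for each one, and apply \eqref{eq:circle}.
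\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:count}]
Suppose that the statement fails. Choose failing pairs $(X_n,R_n)$ as above, and let $\sigma_n$ be the law of $a_{\log R_n}r_\theta X_n$. By Theorem \ref{thm:equi} and \cite[Proposition 1.1 and Theorem 1.2]{Doz}, we can take $R_n$ so large that
\[
\sigma_n\to\mu,\qquad\sup_n\int\ell^{-1.2}d\sigma_n<\infty,\qquad N(X_n,R)\le c_{\max}R^2\ \text{ for }R\ge R_n/n.
\]

Let $f\in C_c(\R^2)$ be even and supported off the horizontal axis. Let $\hat f(X)$ be the sum of $f$ over the holonomies of the cylinders of $X$. At almost every point of $\cM$, parallel saddle connections stay parallel on nearby surfaces of $\cM$. No cylinder of bounded length can collapse at such a point: a saddle connection crossing it would converge to a chain parallel to its boundary, and this would force its height to be zero. Hence $\hat f|_\cM$ is almost everywhere continuous. Also $|\hat f|\le C\ell^{-1.1}$ by \cite[Theorem 5.1]{EM01}. Uniform integrability and the Siegel-Veech formula give
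\[
\int\hat f\,d\sigma_n\longrightarrow\int\hat f\,d\mu=\frac{c(\cM)}\pi\int_{\R^2}f.
\]

For a vector $w$ of length $\rho e^t$, the average of $e^{2t}f(a_tr_\theta w)$ over $\theta$ tends, uniformly in $\rho$, to $\frac1{\pi\rho}\int f(x,\rho)\,dx$. Put a mass $R_n^{-2}$ at $|w|/R_n$ for each cylinder holonomy $w$ of $X_n$. It follows that these measures converge on $(0,\infty)$ to $2c(\cM)\rho\,d\rho$. The quadratic upper bound controls their mass near $0$. So $N(X_n,R_n)/R_n^2\to c(\cM)$, a contradiction.
\end{proof}

\section{Coordinates, recurrence and the cocycle}\label{sec:prelim}

\subsection{Transverse coordinates}

Let $\cM^\circ$ be the set of points near which $\cM$ is a single linear piece, fixed pointwise by the automorphisms of the surface. Its complement is a finite union of proper orbit closures. Let $H\subset H^1(M,\R)$ be the real tangent bundle of $\cM$. Since there is no rel, the classes $([\operatorname{Re}\omega],[\operatorname{Im}\omega])\in H\otimes\R^2$ are local coordinates on $\cM^\circ$. The space $H$ is symplectic and is a Hodge substructure \cite{AEM17,Fil16}.

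Let $E_Z\subset H$ be the symplectic complement of the plane spanned by $\operatorname{Re}\omega$ and $\operatorname{Im}\omega$ at $Z$. Put
\[
T_Z=E_Z\otimes\R^2,\qquad d=\dim E_Z,\qquad D=2d.
\]
We assume $d>0$. If $d=0$, only Section \ref{sec:mix} is needed.

The group $G$ acts on $H\otimes\R^2$, by parallel transport on the first factor and linearly on the second, and it preserves $T$. We write $|\cdot|$ for the Hodge norm at the base point. By \cite[\S2]{For02}, the logarithm of the norm of a parallel class changes at rate at most $1$ along $a_t$. For classes in $E$, the rate is bounded away from $1$ on compact sets. In particular,
\[
\|g\|^{-2}|\delta|\le|g\delta|\le\|g\|^2|\delta|.
\]

For small $\delta\in T_Z$, let $Z\oplus\delta$ be the surface with periods $Z+\delta$, rescaled to unit area. Then $g(Z\oplus\delta)=gZ\oplus g\delta$. For $Z$ in a compact subset of $\cM^\circ$, the map $(h,\delta)\mapsto h(Z\oplus\delta)$ is a chart on a uniform neighborhood of $(1,0)$. If $|\delta_0|,|\delta|\le r$ and $X=Z\oplus\delta_0$, then
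\begin{equation}\label{eq:center}
Z\oplus\delta=h(X\oplus\Delta),\qquad\operatorname{dist}(h,1)+|\Delta-(\delta-\delta_0)|\le Cr|\delta-\delta_0|.
\end{equation}
To see this, split $\delta-\delta_0$ along $T_X$ and its symplectic complement. The second component has size $O(r|\delta-\delta_0|)$.

We use the notation
\[
\Sigma(Z,r)=\{Z\oplus\delta:|\delta|\le r\},\qquad
[b_1,b_2,b_3]=\{u_sa_zv_y:|s|\le b_1,\,|z|\le b_2,\,|y|\le b_3\},
\]
and $[b]=[b,b,b]$. The set $[1]\Sigma(Z,e^{-k})$ is the \emph{$k$-plate} centered at $Z$.

We say that $\cL$ \emph{has dimension at least $\alpha$} if the following holds for every compact $K\subset\cM^\circ$. As $k\to\infty$, the $\nu$-measure of any union of at most $e^{\alpha k}$ $k$-plates centered in $K$ tends to $0$, uniformly in the union and in $\nu\in\cL$.

\subsection{Recurrence}

\begin{lem}\label{lem:L}
\begin{enumerate}[(a)]
\item For each $\epsilon>0$, some compact set of generic points has measure at least $1-\epsilon$ for all $\nu\in\cL$.
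\item If $\nu_n\in\cL$ and $J_n$ are intervals with $|J_n|\to\infty$, then $a_{t_n}\nu_n\to\mu$ for some $t_n\in J_n$.
\item There are a compact $K_0\subset\cM^\circ$ and $c_0>0$ such that, for $\nu\in\cL$ and $\tau\ge1$, the set of $Y$ whose orbit $(a_tY)_{0\le t\le\tau}$ spends time less than $c_0\tau$ in $K_0$ has $\nu$-measure $O(e^{-c_0\tau})$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Intersect the sets $\{f_{\cN_i}\le2^iB_{\cN_i}/\epsilon\}$.

(b) Take a limit of the laws of $a_t\nu_n$, with $t$ uniform in $J_n$. It is a probability measure on $\cL$. Its barycenter is invariant under the upper triangular group and gives no mass to any $\cN_i$, so it equals $\mu$. Since $\mu$ is $u_s$-ergodic, the limit is the point mass at $\mu$.

(c) This is the standard argument, as in \cite{Ath06}. Let $f$ be the sum of $f_\emptyset$ and the $f_\cN$ for the components $\cN$ of $\cM\setminus\cM^\circ$. Fix a large integer $M=e^{2t_0}$. Choose $Y$ according to $\nu$ and $s$ uniformly in $[0,1]$, and let $s_n$ be $s$ truncated to $n$ digits in base $M$. Then $Y_n=a_{nt_0}u_{s_n}Y$ is a Markov chain within bounded $G$-distance of $a_{nt_0}u_sY$.

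The increments of $\log f(Y_n)$ are bounded by a constant $C$. By \eqref{eq:margulis} and Jensen's inequality, their conditional mean is at most $-1$ outside a sublevel set of $f$. Let $m$ be the number of visits to this set before time $n$. By the inequalities of Azuma and Markov, outside an event of exponentially small probability,
\[
0\le\log f(Y_n)\le\log f(Y)+n/4-(n-m)+Cm\quad\text{and}\quad\log f(Y)\le n/4.
\]
So $m\ge n/(2C+2)$. Take $K_0$ to be a larger sublevel set of $f$.
\end{proof}

For $R\ge2$ put $\cM_R=\{gZ:Z\in K_0,\ \|g\|\le R\}$. By \eqref{eq:margulis}, after enlarging $K_0$, every compact subset of $\cM^\circ$ lies in some $\cM_R$. By equivariance there is $C_0$ with the following two properties for $Z\in\cM_R$. The chart at $Z$ is injective for $\operatorname{dist}(h,1),|\delta|\le R^{-C_0}$. In \eqref{eq:center} we have $\operatorname{dist}(h,1)\le R^{C_0}r^2$ and $|\Delta|\le R^{C_0}r$ whenever $r\le R^{-C_0}$.

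\begin{lem}\label{lem:pieces}
Let $k$ be large, $0\le\tau\le k/100$, $R\le e^{\sqrt k}$, $Z\in\cM_R$, $r\le e^{-k+\tau}$ and $0<b,b_2,b_3\le1$. Then $a_{-\tau}[b]\Sigma(Z,r)$ is covered by at most $\lceil b/b_2\rceil\lceil e^{2b}be^{2\tau}/b_3\rceil$ \emph{pieces} with the following property. For every point $Y$ of a piece there is $h\in[be^{-2\tau},b_2,b_3]$ such that, with $X=h^{-1}Y$, the piece lies in
\[
[be^{-2\tau}+e^{-k},\,b_2+e^{-k},\,b_3+e^{-k}]\cdot\{X\oplus\Delta:|a_\tau\Delta|\le CR^{C_0}r\}.
\]
\end{lem}

\begin{proof}
We have $a_{-\tau}[b]=[be^{-2\tau},b,be^{2\tau}]a_{-\tau}$. Cutting the range of $(z,y)$ into rectangles gives the pieces $[be^{-2\tau},b_2,b_3]\,g\,\Sigma(Z,r)$, where $g=a_zv_ya_{-\tau}$ and $a_\tau g$ is bounded. Write $Y=hg(Z\oplus\delta_0)$. Apply \eqref{eq:center} at $Z\oplus\delta_0$, and then apply $g$. The resulting error in $G$ is $O(R^{C_0}r^2e^{2\tau})$, which is much smaller than $e^{-k}$.
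\end{proof}

\subsection{Slow subspaces}

Let $\lambda_1\ge\dots\ge\lambda_d$ be the Lyapunov exponents of $\mu$ on $E$. They are symmetric about $0$, and $0<\lambda_1<1$ by \cite{Fil17,For02}. The exponents $\chi_1\le\dots\le\chi_D$ on $T$ are the numbers $\pm1+\lambda_i$, and their sum is $0$.

Let $Z$ range over a compact set of generic points, let $s$ be uniform in $[-1,1]$, and let $\tau\to\infty$. Write $A_s$ for the action of $a_\tau u_s$ on $T_Z$. In unitary frames, $A_s$ belongs to $\mathbf L=Sp(E)\times SL_2(\R)$. All limits in this subsection are uniform in $Z$.

\begin{lem}\label{lem:growth}
Consider an irreducible representation of $\mathbf L$, with top Lyapunov exponent $\chi$. In it, $\tau^{-1}\log\|A_s\|$ and $\tau^{-1}\log|A_s\xi|$ tend to $\chi$ in probability, uniformly over unit vectors $\xi$.
\end{lem}

\begin{proof}
This is a variant of \cite{CE15}. The algebraic hull of $H$ is the stabilizer of the tautological plane in $Sp(H)$ \cite[Theorem 1.2]{EFW18}, that is, $\mathbf L$. So the associated bundle has no proper nonzero measurable $G$-invariant subbundle. By \cite[Theorem 1.3]{BEW20}, any lift of $\mu$ to the projectivized bundle that is invariant under the upper triangular group is carried by the top Lyapunov subspace.

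Take any sequence $(Z,\xi,\tau)$, and choose $t$ uniformly in $[0,\tau]$. By \eqref{eq:margulis}, every limit of the laws of $a_tu_s(Z,[\xi])$ is such a lift. The logarithmic derivative of the norm along $a_t$ is bounded and continuous. Hence the mean of $\tau^{-1}\log|A_s\xi|$ tends to $\chi$.

Let $\phi_t(Y)$ be $t^{-1}$ times the logarithm of the norm of $a_t$ on the fiber at $Y$. Subadditivity gives $\log\|A_s\|\le\int_0^\tau\phi_t(a_{t'}u_sZ)\,dt'+O(t)$. Since $\phi_t\to\chi$ in $L^1(\mu)$, we get $\tau^{-1}\log\|A_s\|\le\chi+o(1)$ in probability. The two estimates together prove the lemma.
\end{proof}

Applying this to the summands of the exterior powers shows that the singular values of $A_s$ are $e^{\chi_i\tau+o(\tau)}$ in probability. For each $w$ with $\chi_w<\chi_{w+1}$, let $W_s=W_s^w$ be the span of the $w$ most contracted singular directions. Since $\lambda_1<1$, it has the form
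\begin{equation}\label{eq:W}
F\otimes e\quad(w\le d)\qquad\text{or}\qquad E\otimes e+F\otimes\R^2\quad(w>d).
\end{equation}
Here $F\subset E$ is isotropic or coisotropic, and $e\subset\R^2$ is a line. For $w=d$, the space $W_s=E\otimes e$ is within $O(e^{-2\tau})$ of the kernel of
\[
\pi_s(x,y)=x+sy.
\]

\begin{lem}\label{lem:linalg}
For every subspace $S\subset T$ there is $W$ in the $\mathbf L$-orbit of \eqref{eq:W} with $\dim(S\cap W)\le\frac wD\dim S$. If $w\ne d$ and $S\ne T$, then $\frac wD$ can be replaced by $\frac wD-\frac1{D^2}$.
\end{lem}

\begin{proof}
We first check that any $S_0\subset E$ of codimension $j\le d/2$ has an isotropic complement. Write $S_0^\perp=Y_0\oplus Y_1$, with $Y_0$ its radical. Choose an isotropic $Y_0'$ dual to $Y_0$ and orthogonal to $Y_1$. The symplectic complement of $Y_0+Y_0'+Y_1$ has dimension at least $\dim Y_1$, so $Y_1$ embeds in it antisymplectically. The sum of $Y_0'$ and the graph of this embedding is isotropic and pairs perfectly with $S_0^\perp$, as required. By this fact and duality, $F$ can be put in general position with any given subspace of $E$.

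Suppose $w\le d$. For one of any two distinct lines $e$, the space $S\cap(E\otimes e)$ has dimension $m\le\frac12\dim S$. With $F$ in general position,
\[
\dim(S\cap W)=\max(0,m+w-d)\le mw/d\le(w/D)\dim S.
\]
If $w<d$ and $S\ne0,T$, one of these inequalities is strict, and so the gap is at least $1/D$. For $w>d$, take orthogonal complements for the product of the symplectic forms on $E$ and $\R^2$. This exchanges the two types in \eqref{eq:W}.
\end{proof}

\begin{lem}\label{lem:genpos}
There is a constant $r$ with the following property. Fix $m$, and let $s_1,\dots,s_m$ be independent copies of $s$. With probability tending to $1$, the following holds for \emph{every} subspace $S\subset T$. For all but $r$ indices $i$, some $S'\subset S$ makes an angle at least $e^{-o(\tau)}$ with $W_{s_i}$ and has codimension in $S$ at most the bound of Lemma \ref{lem:linalg}.
\end{lem}

\begin{proof}
Let $\omega_s$ be the unit Pl\"ucker vector of $W_s$. Its line is fixed by a Borel subgroup of $\mathbf L$, so it generates an irreducible representation $\cR\subset\Lambda^wT$. Put $r=\dim\cR$. The vector $\omega_s$ is the most contracted direction of $A_s$ in $\cR$, with an exponential gap. Lemma \ref{lem:growth} for $\cR^*$ therefore gives $|\xi(\omega_s)|\ge e^{-o(\tau)}$ in probability, for every unit $\xi\in\cR^*$. Choosing the vectors one at a time, we see that any $r$ of the $\omega_{s_i}$ have determinant at least $e^{-o(\tau)}$.

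By Lemma \ref{lem:linalg} and compactness of the Grassmannians, every $S$ contains an $S'$ of the required codimension for which the map $\omega\mapsto\omega_{S'}\wedge\omega$ on $\cR$ has norm bounded below. This map has size at least $e^{-o(\tau)}$ on all but $r$ of the $\omega_{s_i}$.
\end{proof}

\section{Positive dimension}\label{sec:pos}

\begin{prop}\label{prop:pos}
The family $\cL$ has dimension at least $\alpha$ for some $\alpha>0$.
\end{prop}

If a few plates carry definite mass, then thinner plates carry it at an earlier time. We repeat this infinitely often, so the losses must be summable.

Put $R_k=e^{\sqrt k}$ and $b_k=R_k^{-2C_0}$. A \emph{$k$-cover} is a finite family of boxes $[b_k]\Sigma(Z_i,e^{-k})$, with $Z_i\in\cM_{R_k}$ and weights $p_i\ge0$. Its \emph{cost} is $b_k^3\sum p_i$. Its \emph{value} for $\nu$ is $\int\min(1,\Psi)\,d\nu$, where $\Psi$ is the weighted sum of the indicator functions of the boxes.

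By the bounds on the Hodge norm, there is $c_1\in(0,1)$ such that
\begin{equation}\label{eq:expand}
|a_\tau(x,y)|\ge e^{c_1\tau}|x|\qquad\text{for }(x,y)\in T_Y,
\end{equation}
whenever the orbit of $Y$ spends time at least $c_0\tau$ in $K_0$ during $[0,\tau]$. Below, $c$ denotes positive constants.

\begin{lem}\label{lem:step}
Let $k$ be large, $\tau=k/100$ and $k'=k+c_1\tau/2$. Suppose a $k$-cover has cost $q$ and value $V$ for $\nu\in\cL$. Then some $k'$-cover has cost at most $(1+e^{-c\sqrt k})q$ and value at least $V-e^{-c\sqrt k}-qe^{-c_1\tau/5}$ for $\nu'=a_{-\tau}\nu$.
\end{lem}

\begin{proof}
Write $b=b_k$ and $b'=b_{k'}$. Both $b$ and $b'/b$ are at most $e^{-c\sqrt k}$. Call $Y$ \emph{recurrent} if $Y\in\cM_{R_{k'}/4}$ and \eqref{eq:expand} holds at $Y$. By Lemma \ref{lem:L}(c), this fails on a set of $\nu'$-measure at most $e^{-c\sqrt k}$. Put
\[
S(Y)=[10b']\{Y\oplus\Delta:\ |\Delta|\ge e^{-k'}/4,\ |a_\tau\Delta|\le e^{-k+c_1\tau/10}\}.
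\]
Call $Y$ \emph{good} if it is recurrent and $\nu'(S(Y))\le e^{-c_1\tau/4}$.

\emph{Most points are good.} Fix $Y$, and consider those $|s|\le b'$ for which $u_sY$ is recurrent. The sets $S(u_sY)$ lie in the injective chart at $Y$. By \eqref{eq:expand}, a point of $S(u_sY)$ with transverse coordinate $\Delta=(x,y)$ satisfies $|x+sy|\le Ce^{-0.4c_1\tau}|\Delta|$. For given $\Delta\ne0$, this holds on a set of $s$ of length $O(e^{-0.4c_1\tau})$. Now apply Fubini's theorem, integrate over $Y$, and use the $u_s$-invariance of $\nu'$:
\[
\int_{\text{recurrent}}\nu'(S(Y))\,d\nu'(Y)\le Ce^{-0.4c_1\tau}/b'.
\]
So the points that are not good have measure at most $e^{-c\sqrt k}$.

\emph{Thinning the boxes.} Apply Lemma \ref{lem:pieces} to each box, with $b_2=b_3=b'-e^{-k}$. This gives at most $(1+e^{-c\sqrt k})e^{2\tau}(b/b')^2$ pieces per box, and each piece inherits the weight of its box. Discard the pieces that contain no good point. In every other piece choose a good $Y$, and let $X\in\cM_{R_{k'}}$ be the point given by that lemma. With $b^*=be^{-2\tau}+e^{-k}$, replace the piece by
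\[
\Pi=[b^*,b',b']\,\Sigma(X,e^{-k'}).
\]
Consider the part of the piece outside $\Pi$. Its translates by $u_s$, for $s\in4b^*\mathbb Z$ and $|s|\le b'$, are disjoint and lie in $S(Y)$. So this part has measure $O(e^{-c_1\tau/4}b^*/b')$. Summed with the weights, these losses are $O(q\,b'^{-3}e^{-c_1\tau/4})$, which is at most $qe^{-c_1\tau/5}$.

\emph{Averaging.} Average the weighted sum of the $1_\Pi$ over $u_s$, $|s|\le b'-b^*$. The value does not decrease, because $\nu'$ is invariant and $\min(1,\cdot)$ is concave. The average of $1_\Pi$ is at most $b^*/(b'-b^*)$ times the indicator function of $[b']\Sigma(X,e^{-k'})$. We obtain a $k'$-cover of cost at most
\[
\sum p_i\cdot(1+e^{-c\sqrt k})\,\frac{e^{2\tau}b^2}{b'^2}\cdot\frac{b^*}{b'-b^*}\cdot b'^3.
\]
After decreasing $c$, this is at most $(1+e^{-c\sqrt k})q$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:pos}]
Take $\alpha=c_1/2000$. Suppose that, for arbitrarily large $k$, some $\nu\in\cL$ gives mass $\epsilon$ to $e^{\alpha k}$ $k$-plates centered in a fixed compact set. Put $\bar\nu=\int_0^1a_z\nu\,dz\in\cL$. Saturate the plates by $\{a_z:0\le z\le1\}$ and cut them into boxes. After changing $k$ by a constant, this gives a $k$-cover of cost $q\le e^{2\alpha k}$ and value at least $\epsilon$ for $\bar\nu$.

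Fix one such large $k$ and iterate Lemma \ref{lem:step}. The scales $k_j$ grow geometrically, so the errors are summable. We get times $t_j$, and $k_j$-covers of cost at most $2q$ and value at least $\epsilon/2$ for $a_{-t_j}\bar\nu$.

By Lemma \ref{lem:L}(b), choose $\tau_j\in[k_j/200,k_j/100]$ so that $\nu_j=a_{-t_j-\tau_j}\nu$ tends to $\mu$. Choose a compact $K\subset\cM^\circ$ of measure at least $1-\epsilon/4$ for all of $\cL$, and a number $\rho$ much smaller than the size of the charts on $K$. Write $b=b_{k_j}$ and $\tau=\tau_j$. By Lemma \ref{lem:pieces}, the image of each box under $a_{-\tau}$ is covered by $O(be^{2\tau})$ pieces. Each piece meeting $K$ lies in a set
\[
\Pi=[2be^{-2\tau},2b,2\rho]\,\Sigma(X,e^{-k_j/2}),
\]
with $X$ in a fixed compact subset of $\cM^\circ$.

There are at least $cb^{-2}e^{2\tau}$ disjoint translates $a_zu_s\Pi$ inside $[4\rho]\Sigma(X,e^{-k_j/2})$. Hence
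\[
\int_0^1a_z\nu_j(\Pi)\,dz\le Cb^2e^{-2\tau}\int_{-1}^2a_z\nu_j\big([4\rho]\Sigma(X,e^{-k_j/2})\big)\,dz.
\]
The last integral tends to $0$ uniformly in $X$, since $\nu_j\to\mu$ and $\mu$ gives no mass to $G$-orbits. So the value of the $k_j$-cover is at most $\epsilon/4+o(1)q$. This is a contradiction as $j\to\infty$.
\end{proof}

\section{Projection estimates}\label{sec:proj}

In this section $k\to\infty$, $\tau=k/100$, and $Z$ ranges over a compact set of generic points. Let $\theta$ be a compactly supported finite measure on $T_Z\cong\R^d\times\R^d$. Choose $\delta$ according to $\theta$, normalized, and independently choose $s$ uniformly in $[-1,1]$. An inequality with error $o(k)$ means that, for each $\zeta>0$, it holds with error $\zeta k$ with probability tending to $1$. All data may depend on $k$, so the estimates are uniform in $Z$ and $\theta$.

Let $B(\kappa)$ be the ball of radius $e^{-\kappa}$. For a symmetric convex body $Q$, put
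\[
I(Q)=-\log\theta(\delta+Q),\qquad I(\kappa)=I(B(\kappa)).
\]
The following hold with errors $O(1)$ that are bounded in mean.
\begin{enumerate}[({I}1)]
\item If $Q\subset Q'$, then $0\le I(Q)-I(Q')\le\log(\vol Q'/\vol Q)+O(1)$.
\item $I(Q\cap Q')+I(Q+Q')\le I(Q)+I(Q')+O(1)$.
\item Split $\theta$ into parts, at most $n$ of which meet any translate of $Q$. Replacing $\theta$ by the part containing $\delta$ increases $I(Q)$ by at most $\log n+O(1)$.
\end{enumerate}
Indeed, if a cell is split into $n$ parts, then its mass divided by the mass of the part containing $\delta$ has mean at most $n$. This lets us replace $\delta+Q$ by the cell containing $\delta$ in a tiling by comparable boxes, and it gives (I1) and (I3). Any two bodies are comparable to dyadic boxes in a common basis. For the resulting nested tilings, the ratio of cell masses $p(Q)p(Q')/(p(Q\cap Q')p(Q+Q'))$ has mean at most $1$, which gives (I2). The same basis shows that $\log\vol$ satisfies (I2) with equality, up to $O(1)$.

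\subsection{No loss of dimension}

A \emph{slab} is the region between two parallel hyperplanes.

\begin{lem}\label{lem:slice}
Let $\kappa<\kappa'\le\kappa+k$ and $\Theta_s=B(\kappa)\cap(W^w_s+B(\kappa'))$. With $c=w/D$,
\[
I(\Theta_s)\ge(1-c)I(\kappa')+cI(\kappa)-o(k).
\]
If $w\ne d$ and $\theta$ is carried by a slab of width $e^{-\kappa'}$, the same holds with $c=w/D-1/D^2$.
\end{lem}

\begin{proof}
By (I3) we may restrict $\theta$ to a cube of side $e^{-\kappa}$. After rescaling, $\kappa=0$ and $\theta$ is a probability measure on the unit cube. Put $B'=B(\kappa')$.

\emph{Fixing finitely many directions.} Suppose that the inequality fails along a sequence. Since $I(B')\le Dk+o(k)$, we may pigeonhole its value. We find constants $\epsilon,\zeta>0$, a number $\beta$ depending on $k$, and an event $\cE$ of probability at least $\epsilon$ on which
\[
I(B')\ge\beta,\qquad I(\Theta_s)\le(1-c)\beta-\zeta k.
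\]
Fix a large $m$. For independent $s_1,\dots,s_m$, the intersection of the sections $\cE_{s_i}$ has mean $\theta$-measure at least $\epsilon^m$. So we can choose the $s_i$ to satisfy Lemma \ref{lem:genpos}, with this intersection having measure at least $\epsilon^m/2$.

Let $\theta'$ be the normalized restriction of $\theta$ to the intersection, and put $h(Q)=-\int\log\theta'(\delta+Q)\,d\theta'(\delta)$. Then $h(B')\ge\beta-O(1)$. The intersection is covered by $O(e^{(1-c)\beta-\zeta k})$ translates of $\Theta_{s_i}$, so $h(\Theta_{s_i})\le(1-c)\beta-\zeta k+O(1)$. It therefore suffices to prove
\begin{equation}\label{eq:BL}
\frac1m\sum_i h(\Theta_{s_i})\ge(1-c)h(B')-\zeta k/2.
\end{equation}

\emph{A chain of convex bodies.} Put $v(Q)=\log(\vol Q/\vol B')$. Let $U_0$ be the unit ball. In the second case of the lemma, intersect it with the centered slab of width $2e^{-\kappa'}$ parallel to the given one. In both cases $h(U_0)=O(1)$. Fix a large $M$. For $1\le j\le M$, let $U_j$ minimize $h(U)+\frac jMv(U)$, up to $O(1)$, among symmetric convex bodies $B'\subset U\subset U_{j-1}$. By (I1) we may take $U_M=B'$.

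Comparing $U_j$ with $U_{j+1}$ gives $h(U_{j+1})-h(U_j)\ge\frac jM(v(U_j)-v(U_{j+1}))-O(1)$. Summing over $j$,
\begin{equation}\label{eq:chain1}
\frac1M\sum_{j=0}^{M-1}v(U_j)\le h(B')+Dk/M+O(M).
\end{equation}
Now let $\Theta=\Theta_{s_i}$ and $Q_j=\Theta\cap U_j$, and let $U'$ be the convex hull of $Q_j\cup U_{j+1}$. By (I2) and the minimality of $U_{j+1}$, up to errors $O(1)$,
\[
h(Q_{j+1})-h(Q_j)\le h(U_{j+1})-h(U')\le\tfrac{j+1}M\big(v(U')-v(U_{j+1})\big)=\tfrac{j+1}M\big(v(Q_j)-v(Q_{j+1})\big).
\]
Sum these inequalities, and use $h(Q_0)\le h(\Theta)+O(1)$, to get
\begin{equation}\label{eq:chain2}
h(B')-h(\Theta)\le\frac1M\sum_{j=0}^{M-1}v(\Theta\cap U_j)+O(M).
\end{equation}

\emph{Volumes.} Fix $U=U_j$. It is comparable to an ellipsoid with semiaxes $\rho_1\ge\dots\ge\rho_D\ge\rho_{D+1}:=e^{-\kappa'}$. Let $S_l$ be the span of the $l$ longest axes. For all but $Dr$ indices $i$, Lemma \ref{lem:genpos} applies to every $S_l$. Fix such an $i$.

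The part of $\Theta\cap U$ in the ball of radius $\rho_l$ lies within $O(\rho_{l+1})$ of both $S_l$ and $W_{s_i}$. It is therefore covered by $e^{o(k)}(\rho_l/\rho_{l+1})^{cl}$ balls of radius $\rho_{l+1}$. In the slab case this also holds for $l=D$, since then $\rho_D=O(\rho_{D+1})$. By convexity and symmetry, $\Theta\cap U$ has no more volume in any such ball than in the centered one, up to a constant factor. Multiplying over $l$,
\[
v(\Theta\cap U)\le c\sum_l l\log(\rho_l/\rho_{l+1})+o(k)=c\,v(U)+o(k).
\]
For the other indices use $v(\Theta\cap U)\le Dk$. Average \eqref{eq:chain2} over $i$ and apply \eqref{eq:chain1}. The total error is $O(k/m+k/M)+o(k)$, which proves \eqref{eq:BL} for large $m$ and $M$.
\end{proof}

Put
\[
Q_s(\kappa)=\{\xi\in T_Z:|A_s\xi|\le e^{-\kappa}\}.
\]
Its semiaxes are $e^{-\kappa-\chi_i\tau+o(k)}$. Let $\kappa_0<\dots<\kappa_l$ be a subdivision of $[\kappa+\chi_1\tau,\kappa+\chi_D\tau]$, of bounded size, containing all the scales $\kappa+\chi_i\tau$. Let $w_j$ be the number of $i$ with $\kappa+\chi_i\tau\le\kappa_j$. Put $\Theta_j=B(\kappa_j)\cap(W_s^{w_j}+B(\kappa_{j+1}))$, and define the \emph{defect} of the $j$th interval by
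\[
\mathrm{def}_j=I(\Theta_j)-(1-w_j/D)I(\kappa_{j+1})-(w_j/D)I(\kappa_j).
\]
Lemma \ref{lem:slice} says that $\mathrm{def}_j\ge-o(k)$.

Apply (I2) to $Q^{j+1}$ and $B(\kappa_j)$, where $Q^j=Q_s(\kappa)+B(\kappa_j)$. This gives $I(Q^{j+1})-I(Q^j)\ge I(\Theta_j)-I(\kappa_j)-o(k)$. Summing over $j$,
\begin{equation}\label{eq:multi}
I(Q_s(\kappa))\ge\frac1D\sum_{i=1}^DI(\kappa+\chi_i\tau)+\sum_j\mathrm{def}_j-o(k).
\end{equation}

\subsection{Gain of dimension}

\begin{lem}\label{lem:fourier}
Let $0<\alpha<2d$, $\epsilon_0=(2d-\alpha)/(8d)$ and $c>0$. There is $\eta>0$ with the following property. Let $\theta$ have mass at most $1$ on the unit cube of $\R^d\times\R^d$. Suppose that balls of radius $\rho$ have mass at most $\rho^{\alpha-\eta}$, and slabs of width $\rho^{\epsilon_0}$ have mass at most $\rho^c$. Let $\cE$ be a set of pairs $(\delta,s)$, $|s|\le1$, such that each $\pi_s(\cE_s)$ is covered by $\rho^{-\alpha/2-\eta}$ balls of radius $\rho$. Then $(\theta\times\mathrm{Leb})(\cE)\to0$ uniformly as $\rho\to0$.
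\end{lem}

\begin{proof}
Suppose the measure is at least $\epsilon$. Implied constants may depend on $\epsilon$. By H\"older's inequality, the set of $(\delta,s_1,s_2,s)$ with $\delta\in\cE_{s_1}\cap\cE_{s_2}\cap\cE_s$ has measure $\gg1$. We may require the three parameters to be separated by a constant. We may also require the $\rho$-cube containing $\pi_{s_2}\delta$ to have $\pi_{s_2}\theta$-mass at least $\rho^{\alpha/2+2\eta}$, since this excludes a set of measure $O(\rho^\eta)$. Fix $s_1,s_2$ for which the remaining pairs $(\delta,s)$ have measure $\gg1$.

Let $\sigma_1$ put mass $\rho^{\alpha/2}$ at the center of each $\rho$-cube meeting $\pi_{s_1}(\cE_{s_1})$, and let $\sigma_2=\pi_{s_2}\theta$. Use the coordinates $(x_1,x_2)=(\pi_{s_1}\delta,\pi_{s_2}\delta)$. On a product of $\rho$-cubes containing a remaining $\delta$, the $\theta$-mass is $\ll\rho^{-3\eta}$ times the $\sigma_1\times\sigma_2$-mass. Moreover, $\pi_s\delta$ is a multiple of $x_1+tx_2$, where $t=(s-s_1)/(s_2-s)$.

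Hence, for a bounded set of $t$ of measure $\gg1$, the image of $\sigma_1\times\sigma_2$ under $x_1+tx_2$ gives mass $\gg\rho^{3\eta}$ to a union of $O(\rho^{-\alpha/2-\eta})$ balls of radius $\rho$. By the Cauchy-Schwarz inequality and Plancherel's theorem,
\[
\rho^{\alpha/2+7\eta}\ll\rho^d\int_{|\xi|\le1/\rho}|\hat\sigma_1(\xi)|^2\int_\R|\hat\sigma_2(t\xi)|^2e^{-t^2}\,dt\,d\xi.
\]
The frequencies $|\xi|\le\rho^{-2\epsilon_0}$ contribute $O(\rho^{d-2d\epsilon_0-2\eta})$. For the others, the inner integral is a constant times
\[
\iint e^{-(\xi\cdot(x-x'))^2/4}\,d\sigma_2(x)\,d\sigma_2(x'),
\]
which is $O(\rho^c)$ by the hypothesis on slabs. Also $\rho^d\int_{|\xi|\le1/\rho}|\hat\sigma_1|^2\ll\rho^{\alpha/2-\eta}$. Thus
\[
\rho^{\alpha/2+7\eta}\ll\rho^{d-2d\epsilon_0-2\eta}+\rho^{\alpha/2-\eta+c}.
\]
Since $d-2d\epsilon_0>\alpha/2$, this is false for small $\eta$.
\end{proof}

Put $a=1-\lambda_1$, so that $\chi_d=-a$ and $\chi_{d+1}=a$, and put $\kappa_\pm=k\pm a\tau$. We now compare the boxes at the scales $\kappa_\pm$. One of them rules out concentration near hyperplanes, and Lemma \ref{lem:fourier} then applies to the other.

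\begin{prop}\label{prop:gain}
For $0<\alpha<D$ there is $\eta_0>0$ with the following property. Suppose that, for each choice of $\kappa\in[k-2\tau,k+2\tau]$, we have $I(\kappa)\ge\alpha\kappa-\eta_0k$ with probability tending to $1$. Then the event
\[
\cE=\{I(Q_s(\kappa))\le\alpha\kappa+\eta_0k\ \text{ for both }\kappa=\kappa_+\text{ and }\kappa=\kappa_-\}
\]
has probability tending to $0$.
\end{prop}

\begin{proof}
We discard events of probability $o(1)$ freely. Implied constants do not depend on $\eta_0$. Since $\sum\chi_i=0$, inequality \eqref{eq:multi} shows that on $\cE$ all defects of both boxes are $O(\eta_0k)$. It also shows that $I(\kappa)=\alpha\kappa+O(\eta_0k)$ at all the scales $\kappa=\kappa_\pm+\chi_i\tau$.

As $\lambda_1>0$, there is a smallest exponent $a'>a$. Put $L=\min(2a,a'-a)\tau$. Both $k$ and $k+L$ are among the scales just listed. On the interval $[k,k+L]$, the box $Q_s(\kappa_+)$ has $w=d$, while $Q_s(\kappa_-)$ has $d<w<D$.

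Let $\epsilon_0$ be as in Lemma \ref{lem:fourier}. Put $L'=\epsilon_0L$ and $\zeta k=\alpha L'/(2D^2)$. In each cube $\mathcal C$ of the grid of side $e^{-k}$, successively remove slabs of width $e^{-k-L'}$ whose remaining mass exceeds $e^{-\zeta k}\theta(\mathcal C)$. At most $e^{\zeta k}$ slabs are removed from each cube.

Apply the second case of Lemma \ref{lem:slice} to each removed part. Restriction can only increase $I(k)$ and $I(k+L')$, and by (I3) it increases $I(\Theta_s)$ by at most $\zeta k+O(1)$. So if $(\delta,s)\in\cE$ and $\delta$ was removed, the defect of $Q_s(\kappa_-)$ on $[k,k+L']$ is at least
\[
D^{-2}\big(I(k+L')-I(k)\big)-\zeta k-o(k)\ge\zeta k-O(\eta_0k).
\]
This is impossible for small $\eta_0$. We may thus assume that $\delta$ was not removed.

On $\cE$ we have $I(k+L)-I(k)=\alpha L+O(\eta_0k)$. The defect of $Q_s(\kappa_+)$ on $[k,k+L]$ is small, so its tube $\Theta$ satisfies
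\[
I(\Theta)-I(k)\le\alpha L/2+O(\eta_0k).
\]
Since $L<2\tau$, this tube is comparable to $B(k)\cap(\ker\pi_s+B(k+L))$.

Rescale each cube to unit size and unit mass, using (I3), and put $\rho=e^{-L}$. Restrict the measure to the points that were not removed and whose $\rho$-ball has mass at most $\rho^{\alpha-O(\eta_0)}$. Slabs of width $\rho^{\epsilon_0}$ then have mass at most $\rho^{\zeta k/L}$. Each $\pi_s(\cE_s)$ is covered by $\rho^{-\alpha/2-O(\eta_0)}$ balls of radius $\rho$, because its points come from tubes of mass at least $\rho^{\alpha/2+O(\eta_0)}$. For small $\eta_0$, Lemma \ref{lem:fourier} applies uniformly to all the cubes.
\end{proof}

\section{Proof of Proposition \ref{prop:main}}\label{sec:main}

\subsection{Passing to linear coordinates}

Let $K_1$ be a compact set of generic points, as in Lemma \ref{lem:L}(a), and let $\rho$ be much smaller than the size of the charts on $K_1$. By \eqref{eq:center} and a Vitali argument, we can cover $K_1$ by cells $[\rho]\Sigma(Z_j,e^{-k/2})$, with $Z_j\in K_1$, so that the enlarged cells $[20\rho]\Sigma(Z_j,3e^{-k/2})$ have bounded overlap.

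Given $\nu'\in\cL$, let $\theta_j$ be the image of $\nu'$, restricted to the $j$th enlarged cell, under the coordinate $\delta\in T_{Z_j}$. Choose $j$ with probability proportional to the mass of $\theta_j$, and then choose $(\delta,s)$ as in Section \ref{sec:proj}. The results of that section apply, since they are uniform.

The probability of an event depending only on $(j,\delta)$ is comparable to the $\nu'$-measure of the corresponding subset of $\cM$. For $|\kappa-k|\le2\tau$, the subset corresponding to $\{I(\kappa)\le\beta\}$ is covered by $O(e^\beta)$ $\kappa$-plates centered in a fixed compact set. Therefore, if $\cL$ has dimension at least $\alpha'$ and $\alpha''<\alpha'$, then
\begin{equation}\label{eq:frostman}
I(\kappa)\ge\alpha''\kappa\quad\text{with probability tending to }1.
\end{equation}

\begin{lem}\label{lem:transport}
Let $\nu\in\cL$, $\tau=k/100$ and $\nu'=a_{-\tau}\nu$. Suppose that a set of $\nu$-measure at least $\epsilon$ is covered by $n_\kappa$ $\kappa$-plates centered in a fixed compact subset of $\cM^\circ$, for each of one or two values $\kappa\in[k-\tau,k+\tau]$. Choose $K_1$ of measure at least $1-\epsilon/4$ for all of $\cL$. Then, with probability bounded below as $k\to\infty$,
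\[
I(Q_s(\kappa))\le\log n_\kappa+O(1)\quad\text{for each of these }\kappa.
\]
\end{lem}

\begin{proof}
By Lemma \ref{lem:pieces} with $b=1$ and $b_2=b_3=\rho$, the image of each plate under $a_{-\tau}$ is covered by $O(e^{2\tau})$ pieces. Discard the pieces of $\nu'$-measure less than $ce^{-2\tau}/n_\kappa$, with $c$ small. There remains a set of points $Y\in K_1$, of measure at least $\epsilon/2$, that lie in an undiscarded piece for each $\kappa$. Such a piece has $\gg e^{2\tau}$ disjoint translates by $u_t$, $|t|\le\rho$. By invariance,
\begin{equation}\label{eq:heavy}
\nu'\big([8\rho]\{Y\oplus\Delta:|a_\tau\Delta|\le Ce^{-\kappa}\}\big)\gg1/n_\kappa.
\end{equation}

Write $Y=pu_s(Z_j\oplus\delta)$ in a cell containing it, with $p$ lower triangular. The element $a_\tau pa_{-\tau}$ is bounded, and $a_\tau Y$ lies in a fixed compact subset of $\cM^\circ$. By \eqref{eq:center}, the point $a_\tau u_sZ_j$ is within $O(e^{2\tau-k/2})$ of $a_\tau u_s(Z_j\oplus\delta)$. So the Hodge norms at these two points are comparable. The relative error in \eqref{eq:center} is $O(e^{-k/2})$, and $A_s$ magnifies it by at most $O(e^{4\tau})$. Hence the set in \eqref{eq:heavy} lies in the enlarged cell, and its transverse coordinates lie in $\delta+C'Q_s(\kappa)$.

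Finally, the orbits of $u_t$ keep $\delta$ fixed and move the coordinate $s$ at a speed comparable to $1$. So the law of $(\delta,s)$ under $\nu'$, restricted to the $j$th cell, is at most a constant times $\theta_j\times\mathrm{Leb}$. The lemma follows from this and (I1).
\end{proof}

\subsection{Full dimension}

Let $\alpha$ be the supremum of the numbers $\alpha'$ such that $\cL$ has dimension at least $\alpha'$. By Proposition \ref{prop:pos}, $\alpha>0$. We claim that $\alpha\ge D$.

Suppose not. Take $\eta_0$ from Proposition \ref{prop:gain}, and let $\eta=\eta_0/(10D)$. There are $\epsilon>0$ and a sequence $k\to\infty$ for which some $\nu\in\cL$ gives mass at least $\epsilon$ to $e^{(\alpha+\eta)k}$ $k$-plates centered in a fixed compact set.

Apply Lemma \ref{lem:transport} and \eqref{eq:multi}. With probability bounded below,
\[
\frac1D\sum_iI(k+\chi_i\tau)\le(\alpha+\eta)k+o(k).
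\]
By \eqref{eq:frostman}, each term $I(\kappa)$ in this sum is at least $(\alpha-2\eta)\kappa$. Hence $I(\kappa_\pm)\le\alpha\kappa_\pm+4D\eta k$ for both signs, with probability bounded below.

So there is a set, with $a_{-\tau}\nu$-measure bounded below, that is covered by $e^{\alpha\kappa+5D\eta k}$ $\kappa$-plates for both $\kappa=\kappa_+$ and $\kappa=\kappa_-$. Apply Lemma \ref{lem:transport} again, this time to $a_{-\tau}\nu$ and these two scales. The event $\cE$ of Proposition \ref{prop:gain} then has probability bounded below for the measure $a_{-2\tau}\nu$. But the hypothesis of that proposition holds by \eqref{eq:frostman}. This contradiction proves the claim.

\subsection{Mixing}\label{sec:mix}

The action of $G$ on $L^2(\mu)$ has a spectral gap \cite{AG13}. So there is $\gamma>0$ such that correlations under $a_\tau$ are $O(e^{-\gamma\tau})$ times the product of the Sobolev norms along $G$ of the two functions. Fix $0<\eta<\gamma/200$.

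Let $\nu\in\cL$, let $\varphi$ be smooth with compact support in $\cM^\circ$, and let $\epsilon,b>0$ be small. Put $\nu'=a_{-\tau}\nu$, with $\tau=k/100$ large. Choose $h$ at random, with a smooth density supported in $[b]$. Writing $h=pu_s$ with $p$ lower triangular, we get
\[
\iint\varphi(a_\tau hY)\,dh\,d\nu'(Y)=\int\varphi\,d\nu+O(b).
\]

By \eqref{eq:frostman} and the claim above, we may discard mass at most $\epsilon$ from $\nu'$ so that each remaining point lies in a cell where its transverse coordinate satisfies $I(k)\ge(D-\eta)k$. Assign each point to one such cell, and add to its transverse coordinate a uniformly random vector of $B(k)$. After applying $a_\tau h$, this displacement has size $O(e^{2\tau-k})$ near the support of $\varphi$. So it changes the double integral by $o(1)$.

The new transverse marginals have density $O(e^{\eta k})$. After the average over $h$, the resulting measure has a density with respect to $\mu$ whose derivatives along $G$ are $O(e^{\eta k})$. Exponential mixing gives
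\[
\int\varphi\,d\nu=\int\varphi\,d\mu+O(\epsilon)+O(b)+O_{\epsilon,b}(e^{\eta k-\gamma\tau})+o(1).
\]
Let $k\to\infty$, and then let $\epsilon,b\to0$. We conclude that $\nu=\mu$. \qed

\section{Open questions}\label{sec:open}

\begin{question}
Do Theorems \ref{thm:count} and \ref{thm:equi} hold for orbit closures with rel?
\end{question}

We expect that they do, but we have not proved it. Rel directions make the transverse cocycle reducible, so Lemma \ref{lem:linalg} fails. One must then also rule out concentration near rel leaves. Section \ref{sec:pos} does this for $G$-orbits by using exact invariance under $u_s$, and we lack the corresponding invariance under real rel deformations.

\begin{question}
Is there a rate of convergence in Theorem \ref{thm:count}, under a Diophantine condition on $X$?
\end{question}

Our proof gives none, because Lemmas \ref{lem:L}(b) and \ref{lem:growth} rest on measure classification.

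\begin{thebibliography}{EMWM06}
\small

\bibitem[AEM17]{AEM17} A. Avila, A. Eskin, M. M\"oller, \emph{Symplectic and isometric $SL(2,\R)$-invariant subbundles of the Hodge bundle}, J. Reine Angew. Math. \textbf{732} (2017).

\bibitem[AG13]{AG13} A. Avila, S. Gou\"ezel, \emph{Small eigenvalues of the Laplacian for algebraic measures in moduli space, and mixing properties of the Teichm\"uller flow}, Ann. of Math. \textbf{178} (2013).

\bibitem[Ath06]{Ath06} J. Athreya, \emph{Quantitative recurrence and large deviations for Teichmuller geodesic flow}, Geom. Dedicata \textbf{119} (2006).

\bibitem[BCCT08]{BCCT08} J. Bennett, A. Carbery, M. Christ, T. Tao, \emph{The Brascamp-Lieb inequalities: finiteness, structure and extremals}, Geom. Funct. Anal. \textbf{17} (2008).

\bibitem[BEW20]{BEW20} C. Bonatti, A. Eskin, A. Wilkinson, \emph{Projective cocycles over $SL(2,\R)$ actions: measures invariant under the upper triangular group}, Ast\'erisque \textbf{415} (2020).

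\bibitem[BFLM11]{BFLM11} J. Bourgain, A. Furman, E. Lindenstrauss, S. Mozes, \emph{Stationary measures and equidistribution for orbits of nonabelian semigroups on the torus}, J. Amer. Math. Soc. \textbf{24} (2011).

\bibitem[BH24]{BH24} T. B\'enard, W. He, \emph{Multislicing and effective equidistribution for random walks on some homogeneous spaces}, arXiv:2409.03300.

\bibitem[BH25]{BH25} T. B\'enard, W. He, \emph{Effective Brascamp-Lieb inequalities}, arXiv:2511.11091.

\bibitem[Bou10]{Bou10} J. Bourgain, \emph{The discretized sum-product and projection theorems}, J. Anal. Math. \textbf{112} (2010).

\bibitem[BSW22]{BSW22} M. Bainbridge, J. Smillie, B. Weiss, \emph{Horocycle dynamics: new invariants and eigenform loci in the stratum $\cH(1,1)$}, Mem. Amer. Math. Soc. \textbf{280} (2022).

\bibitem[CE15]{CE15} J. Chaika, A. Eskin, \emph{Every flat surface is Birkhoff and Oseledets generic in almost every direction}, J. Mod. Dyn. \textbf{9} (2015).

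\bibitem[CSW]{CSW} J. Chaika, J. Smillie, B. Weiss, \emph{Tremors and horocycle dynamics on the moduli space of translation surfaces}, arXiv:2004.04027.

\bibitem[CWY]{CWY} J. Chaika, B. Weiss, F. Ygouf, \emph{Horocycle dynamics in rank one invariant subvarieties I}, arXiv:2301.12419.

\bibitem[Doz]{Doz} B. Dozier, \emph{Convergence of Siegel-Veech constants}, arXiv:1701.00175.

\bibitem[EFW18]{EFW18} A. Eskin, S. Filip, A. Wright, \emph{The algebraic hull of the Kontsevich-Zorich cocycle}, Ann. of Math. \textbf{188} (2018).

\bibitem[EM01]{EM01} A. Eskin, H. Masur, \emph{Asymptotic formulas on flat surfaces}, Ergodic Theory Dynam. Systems \textbf{21} (2001).

\bibitem[EM18]{EM18} A. Eskin, M. Mirzakhani, \emph{Invariant and stationary measures for the $SL(2,\R)$ action on moduli space}, Publ. Math. IH\'ES \textbf{127} (2018).

\bibitem[EMM15]{EMM15} A. Eskin, M. Mirzakhani, A. Mohammadi, \emph{Isolation, equidistribution, and orbit closures for the $SL(2,\R)$ action on moduli space}, Ann. of Math. \textbf{182} (2015).

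\bibitem[EMS03]{EMS03} A. Eskin, H. Masur, M. Schmoll, \emph{Billiards in rectangles with barriers}, Duke Math. J. \textbf{118} (2003).

\bibitem[EMWM06]{EMWM06} A. Eskin, J. Marklof, D. Witte Morris, \emph{Unipotent flows on the space of branched covers of Veech surfaces}, Ergodic Theory Dynam. Systems \textbf{26} (2006).

\bibitem[EMZ03]{EMZ03} A. Eskin, H. Masur, A. Zorich, \emph{Moduli spaces of abelian differentials: the principal boundary, counting problems, and the Siegel-Veech constants}, Publ. Math. IH\'ES \textbf{97} (2003).

\bibitem[Fil16]{Fil16} S. Filip, \emph{Semisimplicity and rigidity of the Kontsevich-Zorich cocycle}, Invent. Math. \textbf{205} (2016).

\bibitem[Fil17]{Fil17} S. Filip, \emph{Zero Lyapunov exponents and monodromy of the Kontsevich-Zorich cocycle}, Duke Math. J. \textbf{166} (2017).

\bibitem[For02]{For02} G. Forni, \emph{Deviation of ergodic averages for area-preserving flows on surfaces of higher genus}, Ann. of Math. \textbf{155} (2002).

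\bibitem[For19]{For19} G. Forni, \emph{Limits of geodesic push-forwards of horocycle invariant measures}, arXiv:1908.11037.

\bibitem[Kau68]{Kau68} R. Kaufman, \emph{On Hausdorff dimension of projections}, Mathematika \textbf{15} (1968).

\bibitem[Lin]{Lin} Z. Lin, \emph{Polynomially effective equidistribution for certain unipotent subgroups in quotients of perfect Lie groups}, arXiv:2511.15696.

\bibitem[LMW]{LMW} E. Lindenstrauss, A. Mohammadi, Z. Wang, \emph{Effective equidistribution for some one parameter unipotent flows}, Ann. of Math. \textbf{204} (2026).

\bibitem[McM07]{McM07} C. McMullen, \emph{Dynamics of $SL_2(\R)$ over moduli space in genus two}, Ann. of Math. \textbf{165} (2007).

\bibitem[San]{San} A. Sanchez, \emph{Effective equidistribution of large dimensional measures on affine invariant submanifolds}, arXiv:2306.06740.

\bibitem[Vee89]{Vee89} W. Veech, \emph{Teichm\"uller curves in moduli space, Eisenstein series and an application to triangular billiards}, Invent. Math. \textbf{97} (1989).

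\end{thebibliography}

\end{document}
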